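# Zeeman's tolerance stability conjecture is false in every dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeeman's tolerance stability conjecture, published by Takens in 1971, asserts that the set of orbit closures of a generic diffeomorphism varies continuously under perturbation. We disprove it on every closed manifold of dimension at least 3, in every $C^r$ topology, $1\le r\le\infty$. The counterexamples form an open set of Axiom A diffeomorphisms without cycles. The same set shows that orbital shadowing is not generic. We also treat vector fields in dimension at least 4. For volume-preserving diffeomorphisms in dimension at least 3, tolerance stability is equivalent to the Anosov property on a $C^1$-open and dense set.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold. For a compact metric space $Y$, let $\mathcal K(Y)$ be the space of its nonempty compact subsets, with the Hausdorff metric. For a homeomorphism $f$ of $M$, put
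$$\Gamma_f(x)=\overline{\{f^k(x):k\in\mathbb Z\}}\in\mathcal K(M),\qquad \mathbf{Orb}(f)=\overline{\{\Gamma_f(x):x\in M\}}\in\mathcal K(\mathcal K(M)).$$

An element $f$ of a space $\mathcal D$ of dynamical systems is **tolerance stable** in $\mathcal D$ if $\mathbf{Orb}|_{\mathcal D}$ is continuous at $f$. Explicitly, for every $\varepsilon>0$ and every $g\in\mathcal D$ close enough to $f$, each orbit closure of either map is $\varepsilon$-close to an orbit closure of the other.

**Conjecture** (Zeeman; see [T1] and [C2, §4.4]). *The tolerance stable diffeomorphisms form a residual subset of $\mathrm{Diff}^r(M)$.*

A related property is **orbital shadowing**: for every $\varepsilon>0$ there is $\delta>0$ such that the closure of each bi-infinite $\delta$-pseudo-orbit is $\varepsilon$-close to some $\Gamma_f(x)$. Both definitions apply to vector fields, with trajectories and pseudotrajectories as in [PT].

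### Previous results

- Takens [T1] proved that two one-sided weakenings of tolerance stability are generic.
- White [W] showed that the conjecture cannot hold for arbitrary subspaces $\mathcal D$ of homeomorphisms. This did not decide the case $\mathcal D=\mathrm{Diff}^r(M)$.
- For the space of all homeomorphisms of $M$, the conjecture was proved by Odani [O] in dimension at most 3 and by Mazur [M] in general. See [K, §4] for a survey.
- Crovisier [C1] proved that, $C^1$-generically, pseudo-orbits are Hausdorff approximated by *finite segments* of orbits. Criteria for the conjecture appear in [T2, C1]. It is recorded as open in [C2, §4.4].
- Ordinary shadowing is not generic [BDT, AD]. This does not decide the question for the weaker orbital shadowing property.
- $C^1$-robust orbital shadowing implies structural stability. This is due to Pilyugin, Rodionova and Sakai [PRS] for diffeomorphisms, and to Pilyugin and Tikhomirov [PT, Theorem 1] for nonsingular vector fields.

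### New results

Call a $C^1$-open set $\mathcal U$ of diffeomorphisms or vector fields **intolerant** if:

- for every $1\le r\le\infty$, no $C^r$ element of $\mathcal U$ is tolerance stable in the space of $C^r$ systems; and
- no Kupka–Smale element of $\mathcal U$ has orbital shadowing.

Smooth systems are $C^1$-dense, and Kupka–Smale systems are $C^r$-generic. So a nonempty intolerant set shows that, for every $r$, tolerance stability is not even dense and orbital shadowing is not generic.

**Theorem A.** *If $\dim M\ge3$, then $\mathrm{Diff}^1(M)$ contains a nonempty intolerant open set consisting of Axiom A diffeomorphisms without cycles. In particular, Zeeman's conjecture is false in $\mathrm{Diff}^r(M)$ for every $1\le r\le\infty$.*

**Theorem B.** *If $\dim M\ge4$, there is a nonempty intolerant open set of $C^1$ vector fields on $M$.*

The next two theorems show that the failure is widespread. The *index* $u(\Lambda)$ of a hyperbolic set is the dimension of its unstable bundle. Robust cycles are defined in §5.

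**Theorem C.**

1. *The set of diffeomorphisms with a $C^1$-robust heterodimensional cycle contains an open and dense intolerant subset.*
2. *If a $C^1$-generic diffeomorphism is tolerance stable, then periodic orbits in the same chain recurrence class have the same index. If it also has finitely many chain recurrence classes, it is Axiom A without cycles.*
3. *On an open and dense subset of the $C^1$-robustly transitive diffeomorphisms, tolerance stability is equivalent to being Anosov.*

**Theorem D.** *Let $\dim M\ge3$ and let $m$ be a smooth volume form. There is an open and dense set $\mathcal G\subset\mathrm{Diff}^1_m(M)$ such that, for every $1\le r\le\infty$, a $C^r$ element of $\mathcal G$ is tolerance stable in $\mathrm{Diff}^r_m(M)$ if and only if it is Anosov.*

For example, tolerance stability is nowhere dense in $\mathrm{Diff}^1_m(S^3)$.

Finally, the Axiom A examples of Theorem A cannot exist on surfaces.

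**Theorem E.** *If $\dim M=2$ and $1\le r\le\infty$, a $C^r$-generic Axiom A diffeomorphism without cycles is tolerance stable.*

Thus Smale's conjecture on the $C^1$-density of hyperbolicity on surfaces would imply Zeeman's conjecture in $\mathrm{Diff}^1(M)$ for surfaces. We do not settle the remaining surface case, or the case of three-dimensional flows.

### The idea

We start from the idea behind [PT, Theorem 1] and [PRS]. The Hausdorff distance forgets time, but it still detects a heteroclinic connection. An orbit close as a set to a connection from $P$ to $Q$ must itself connect $P$ to $Q$. Otherwise it would leave along an invariant manifold that the set does not contain. A nontransverse connection therefore gives a discontinuity of $\mathbf{Orb}$.

Such connections between periodic orbits occur only on a meagre set, so this alone says nothing about the conjecture. We replace the connection by a chain from $P$ to $Q$ through hyperbolic sets. The discontinuity survives, and a *blender* in the sense of Bonatti and Díaz [BD1] makes the chain persist on an open set. Using a nontrivial hyperbolic set to make nontransversality persist goes back to Smale [S].

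### Standard facts

We use the following facts from hyperbolic theory [KH, Sh].

- **(H1)** Hyperbolic sets have continuations under $C^1$ perturbation, given by conjugacies close to the identity. Compact pieces of their stable and unstable manifolds vary continuously in the $C^1$ topology.
- **(H2)** A hyperbolic set has a neighbourhood $V$ such that, for each $\eta>0$, all sufficiently accurate pseudo-orbits in $V$ are $\eta$-shadowed by orbits. This includes one-sided pseudo-orbits [KH, Theorem 18.1.2].
- **(H3)** The union of two hyperbolic sets of the same index with a transverse heteroclinic orbit between them is hyperbolic.
- **(H4)** A diffeomorphism is Axiom A without cycles if and only if its chain recurrent set is hyperbolic. This is a $C^1$-open condition.

We write $N_\varepsilon(Y)$ for the open $\varepsilon$-neighbourhood of $Y$.

## 2. An obstruction to tolerance stability

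Let $n=\dim M$ and $f\in\mathrm{Diff}^1(M)$.

**Definition.** A **bridge** of $f$ consists of transitive hyperbolic sets $\Lambda,\Sigma$ with $u(\Lambda)<u(\Sigma)$, hyperbolic periodic orbits $P,Q$, and a point $z$, satisfying the following conditions.

- **(B1)** $\alpha(z)\subset\Lambda$ and $\omega(z)\subset\Sigma$.
- **(B2)** Either $P=\Lambda$; or $P\cap\Lambda=\emptyset$, $u(P)=u(\Lambda)$, and $W^u(P)$ meets the stable manifold of a point of $\Lambda$ transversally at a point $w^-$.
- **(B3)** Either $Q=\Sigma$; or $Q\cap\Sigma=\emptyset$, $u(Q)=u(\Sigma)$, and $W^s(Q)$ meets the unstable manifold of a point of $\Sigma$ transversally at a point $w^+$.

By (H1), conditions (B2) and (B3) persist under $C^1$ perturbation. The index condition gives
$$\dim W^u(P)+\dim W^s(Q)=u(\Lambda)+n-u(\Sigma)<n.\tag{1}$$

Fix a bridge. In this section all invariant manifolds are those of $f$. Writing $O(x)$ for the $f$-orbit of $x$, put
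$$A=P\cup O(w^-)\cup\Lambda,\qquad B=\Sigma\cup O(w^+)\cup Q,$$
where $O(w^\pm)$ is omitted if $w^\pm$ is not defined. By (H3), $A$ and $B$ are hyperbolic sets. They have different indices, so they are disjoint. By (B1), the orbit of $z$ is not periodic and meets neither of them. Hence
$$K^-=A\cup\{f^k(z):k\le-1\},\qquad K^0=\{z\},\qquad K^+=B\cup\{f^k(z):k\ge1\}$$
are disjoint compact sets. Their union $K$ is invariant.

Every point of $K\setminus Q$ has $\alpha$-limit set disjoint from $Q$. Every point of $K\setminus P$ has $\omega$-limit set disjoint from $P$. Therefore
$$K\cap W^u(Q)=Q,\qquad K\cap W^s(P)=P.\tag{2}$$

We have $f(K^-)=K^-\cup K^0$ and $f(K^0\cup K^+)=K^+$. So we can fix $\rho>0$ such that the sets $U^*=N_\rho(K^*)$, for $*\in\{-,0,+\}$, are disjoint and satisfy
$$f(U^-)\cap U^+=\emptyset,\qquad f(U^0\cup U^+)\cap(U^-\cup U^0)=\emptyset.\tag{3}$$

**Lemma 1.** *There is $\varepsilon_0>0$ with the following properties. If $y\in N_{\varepsilon_0}(Q)$ and the forward orbit of $y$ stays in $N_{\varepsilon_0}(K)$, then $y\in W^s(Q)$. If $y\in N_{\varepsilon_0}(P)$ and its backward orbit stays in $N_{\varepsilon_0}(K)$, then $y\in W^u(P)$.*

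*Proof.* Choose $s>0$ such that a point whose forward orbit stays within distance $s$ of $Q$ lies in $W^s(Q)$, and likewise for backward orbits and $W^u(Q)$.

Suppose the first assertion fails for every $\varepsilon_0$. Then there are points $y_j\in N_{1/j}(Q)\setminus W^s(Q)$ whose forward orbits stay in $N_{1/j}(K)$. Let $k_j\ge0$ be the first time at which $d(f^{k_j}(y_j),Q)>s$. Since $Q$ is invariant, $k_j\to\infty$.

Let $y$ be a limit point of $f^{k_j}(y_j)$. Then $y\in K$, $d(y,Q)\ge s$, and $d(f^{-k}(y),Q)\le s$ for all $k\ge1$. Thus $y\in (K\cap W^u(Q))\setminus Q$, contradicting (2). The second assertion is symmetric. ∎

**Lemma 2.** *For every $\eta>0$ there are $a\in W^u(P)$ and $b\in W^s(Q)$, both within $\eta$ of $z$, such that $f^{-k}(a)\in N_\eta(K^-)$ and $f^k(b)\in N_\eta(K^+)$ for all $k\ge1$.*

*Proof.* We construct $b$; the construction of $a$ is symmetric.

Let $V$ be the neighbourhood of $B$ given by (H2). Fix $N\ge1$ such that $f^k(z)\in V$ for all $k\ge N$. For each $\delta>0$ we form a forward $\delta$-pseudo-orbit in $K^+\cap V$, starting at $f^N(z)$, as follows.

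Follow the orbit of $z$ until it is very close to $\Sigma$, and jump to $\Sigma$. If $Q\ne\Sigma$, use the transitivity of $\Sigma$ to travel to a point of $\alpha(w^+)$, jump to $O(w^+)$, follow that orbit until it is very close to $Q$, and jump to $Q$. Then follow $Q$ forever.

Given $\eta'\in(0,\eta)$, for small $\delta$ this pseudo-orbit is $\eta'$-shadowed by the orbit of a point $y$. If $\eta'$ is small enough, then $y\in W^s(Q)$ and
$$d(f^{-k}(y),f^{N-k}(z))<\eta\qquad(0\le k\le N).$$
Take $b=f^{-N}(y)$. ∎

A **local translation** is a family of diffeomorphisms $\tau_v$, for $v$ near $0\in\mathbb R^n$, such that:

- $(v,x)\mapsto\tau_v(x)$ is $C^1$, and $\tau_0=\mathrm{id}$;
- $\tau_v=\mathrm{id}$ outside $U^0$;
- the derivative of $v\mapsto\tau_v(z)$ at $0$ is invertible.

**Proposition 3.** *Let $\tau_v$ be a local translation and put $f_v=\tau_v\circ f$.*

*(a) There are $v_j\to0$, $\eta_j\to0$, and orbits of $f_{v_j}$ which lie in $N_{\eta_j}(K)$ and whose closures contain $P\cup Q$.*

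*(b) There is $\varepsilon>0$ such that, for Lebesgue almost every small $v$, no orbit of $f_v$ satisfies the condition*
$$\text{the orbit lies in }N_\varepsilon(K)\text{ and meets both }N_\varepsilon(P)\text{ and }N_\varepsilon(Q).\tag{4}$$
*Moreover, any orbit of $f$ satisfying (4) lies in $W^u(P)\cap W^s(Q)$.*

*Proof.* By the implicit function theorem there are $\sigma>0$, a neighbourhood $V_0$ of $0\in\mathbb R^n$, and a $C^1$ map
$$\Theta:N_\sigma(z)\times N_\sigma(z)\to V_0,\qquad \Theta(z,z)=0,$$
such that, for $a,b\in N_\sigma(z)$ and $v\in V_0$,
$$\tau_v(a)=b\iff v=\Theta(a,b).$$

(a) Take $\eta_j\to0$ with $\eta_j<\min(\rho,\sigma)$. Let $a_j,b_j$ be given by Lemma 2, and put $v_j=\Theta(a_j,b_j)$. Then $v_j\to0$. Since $\tau_{v_j}$ is the identity on $U^\pm$, the sequence
$$\dots,\ f^{-2}(a_j),\ f^{-1}(a_j),\ b_j,\ f(b_j),\ f^2(b_j),\ \dots\tag{5}$$
is an orbit of $f_{v_j}$. It has the required properties.

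(b) Put
$$Z=\Theta\big((W^u(P)\cap N_\sigma(z))\times(W^s(Q)\cap N_\sigma(z))\big).$$
By (1), $Z$ is a countable union of $C^1$ images of manifolds of dimension less than $n$. So it has Lebesgue measure zero.

Fix $0<\varepsilon<\min(\rho,\varepsilon_0,\sigma/2)$. Let $v\in V_0$ be so small that $\tau_v$ moves every point by less than $\sigma/2$. Suppose that an orbit $(y_k)$ of $f_v$ satisfies (4).

Since $\tau_v$ preserves $U^0$ and is the identity elsewhere, (3) holds for $f_v$ as well. The only possible transitions of the orbit are therefore
$$U^-\to U^-,\qquad U^-\to U^0,\qquad U^0\to U^+,\qquad U^+\to U^+.$$
The orbit meets both $U^-$ and $U^+$. After shifting the index, we thus have $y_0\in U^0$, $y_k\in U^-$ for $k<0$, and $y_k\in U^+$ for $k>0$.

Put $b=y_0$ and $a=\tau_v^{-1}(y_0)$. Then $y_k=f^k(b)$ for $k\ge0$ and $y_k=f^k(a)$ for $k<0$. The visit to $N_\varepsilon(Q)$ occurs at a positive time and the visit to $N_\varepsilon(P)$ at a negative time. By Lemma 1, $b\in W^s(Q)$ and $a\in W^u(P)$.

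Also $b\in U^0\cap N_\varepsilon(K)=N_\varepsilon(z)$, so $a,b\in N_\sigma(z)$. Hence $v=\Theta(a,b)\in Z$. If $v=0$, then $a=b\in W^u(P)\cap W^s(Q)$. ∎

**Corollary 4.** *Suppose $f\in\mathrm{Diff}^r(M)$, $1\le r\le\infty$, has a bridge. Then $f$ is not tolerance stable in $\mathrm{Diff}^r(M)$. If $f$ preserves $m$, it is not tolerance stable in $\mathrm{Diff}^r_m(M)$. If $f$ is Kupka–Smale, it does not have orbital shadowing.*

*Proof.* Choose smooth vector fields $Y_1,\dots,Y_n$, supported in $U^0$, which form a basis at $z$. In the volume-preserving case choose them divergence free. The time-one maps $\tau_v$ of $\sum v_iY_i$ form a local translation, and $f_v\to f$ in the relevant $C^r$ space as $v\to0$.

Let $\Gamma_j$ be the closure of the orbit (5). For large $j$, any orbit whose closure is at distance less than $\varepsilon/2$ from $\Gamma_j$ satisfies (4). By Proposition 3(b), there are $v_j'\to0$ for which $f_{v_j'}$ has no such orbit. Hence
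$$d_H\big(\mathbf{Orb}(f_{v_j}),\mathbf{Orb}(f_{v_j'})\big)\ge\varepsilon/2$$
for large $j$. Both sequences of maps tend to $f$, so $\mathbf{Orb}$ is discontinuous at $f$.

The sequences (5) are also pseudo-orbits of $f$, with errors $d(a_j,b_j)\to0$. If $f$ is Kupka–Smale, then $W^u(P)\cap W^s(Q)=\emptyset$ by (1). So for large $j$ no orbit closure of $f$ is at distance less than $\varepsilon/2$ from $\Gamma_j$. ∎

In particular, an open set of diffeomorphisms that all have bridges is intolerant.

## 3. Proof of Theorem A

Let $n\ge3$. We construct an explicit map of a ball and insert it into $M$.

### 3.1. The model

Let $T_0:\mathbb R\to\mathbb R$ be the continuous function that takes the constant values

| interval | $(-\infty,1]$ | $[2,4]$ | $[5,6]$ | $[7,9]$ | $[10,\infty)$ |
|---|---|---|---|---|---|
| value | $0$ | $3$ | $8$ | $0$ | $11$ |

and is affine on $[1,2]$, $[4,5]$, $[6,7]$ and $[9,10]$. The slopes there are $3,5,-8,11$. Let $T$ be the convolution of $T_0$ with an even smooth probability density supported in $[-0.01,0.01]$. Then $T=T_0$ except within $0.01$ of the corners.

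Choose a smooth odd function $\psi$ with $\frac12\le\psi'\le\frac32$, such that $\psi(c)=\frac32c$ for $|c|\le4$ and $\psi'(c)=\frac12$ for $|c|\ge5$. Then
$$\psi(c)\ge c+\tfrac32\qquad(3\le c\le5).\tag{6}$$
Define
$$\varphi_x(c)=\begin{cases}\psi(c),&x\le3.2,\\ \psi(c)-1,&3.8\le x\le5.2,\\ \psi(c)+1,&5.8\le x\le7.2,\\ c/2,&x\ge8.8.\end{cases}$$
In the gaps, interpolate smoothly in $x$ by convex combinations. Each $\varphi_x$ is an increasing diffeomorphism of $\mathbb R$.

For $(x,c,y)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ and $\mu\ge0$, set
$$F_\mu(x,c,y)=\big(T(x)-\mu y_1,\ \varphi_x(c),\ \mu x,\ \mu y_2,\dots,\mu y_{n-2}\big).$$
For $\mu>0$ this is a diffeomorphism of $\mathbb R^n$, with Jacobian $\mu^{n-1}\varphi_x'(c)>0$.

We have $|F_0(p)|\le|p|/2+\mathrm{const}$. So there is a closed round ball $D$ about $0$, of radius at least $100$, such that $F_\mu(D)\subset\operatorname{int}D$ for all small $\mu\ge0$.

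### 3.2. Axiom A

**Lemma 5.** *For small $\mu>0$, the chain recurrent set of $F_\mu|_D$ is hyperbolic.*

*Proof.* The map $T$ has attracting fixed points $0,3,11$, at which $T'=0$. Their basins contain the five intervals in the table and the $0.01$-neighbourhoods of all corners. The half-lines $(-\infty,3.5]$ and $(-\infty,8.5]$ are mapped into $[0,3]$ and $[0,8]$, respectively. It follows that the chain recurrent set of $T$ is contained in
$$\{0,\ 1.5,\ 3\}\ \cup\ C\ \cup\ \{9.9,\ 11\}.$$
Here $1.5$ and $9.9$ are repelling fixed points, and $C$ is the set of points whose forward orbits stay in $[4,5]\cup[6,7]$. On $C$ we have $T'\in\{5,-8\}$.

Let $E$ be the chain recurrent set of $F_0|_D$. It lies in $\{y=0\}$ and projects into the chain recurrent set of $T$. Recall that every point of $E$ is chain recurrent for $F_0|_E$.

Over $x=9.9$ and $x=11$ the fibre map is $c/2$. Over $\{0,1.5,3\}\cup C$ the fibre maps are $\psi$ and $\psi\pm1$. By (6), for each $t\in[3,5]$ these three maps send $\{c\ge t\}$ into $\{c\ge t+\frac12\}$, and $\{c\le-t\}$ into $\{c\le-t-\frac12\}$. So this part of $E$ avoids $\{3\le|c|\le5\}$, and its intersections with $\{c<-5\}$, $\{|c|<3\}$ and $\{c>5\}$ are each invariant.

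Thus $E$ is a finite disjoint union of compact invariant sets, on each of which
$$DF_0=\operatorname{diag}(T'(x),\varphi_x'(c),0,\dots,0)$$
and each diagonal entry has modulus either always at least $\frac32$ or always at most $\frac12$.

The chain recurrent set of a continuous self-map of $D$ is upper semicontinuous in the map. So for small $\mu>0$, every chain recurrent orbit of $F_\mu|_D$ stays near one of these pieces. There $DF_\mu$ is uniformly close to diagonal matrices of the stated form. The cone criterion gives hyperbolicity. ∎

Let $f_0$ be the time-one map of the negative gradient flow of a Morse function on $M$. Near a minimum there is a smooth closed ball that $f_0$ maps into its interior, preserving orientation. Identify this ball with $D$.

By the disc theorem [H, Chapter 8, Theorem 3.1], two orientation-preserving embeddings of a closed $n$-ball into a connected oriented $n$-manifold without boundary differ by a compactly supported ambient isotopy. So there is a diffeomorphism $h$, compactly supported in $\operatorname{int}D$, with $h\circ f_0=F_\mu$ on $D$. Put $f=h\circ f_0$.

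A sufficiently accurate periodic pseudo-orbit of $f$ through a point outside $D$ never enters $D$. It is therefore a pseudo-orbit of $f_0$. So the chain recurrent points of $f$ outside $D$ are among the hyperbolic fixed points of $f_0$, near which $f=f_0$. By Lemma 5 and (H4), $f$ and all $C^1$-nearby diffeomorphisms are Axiom A without cycles.

### 3.3. A persistent bridge

We now show that, if $\mu>0$ is small, every $g$ that is $C^1$-close to $f$ has a bridge.

**The set $\Sigma$.** Put
$$J_-=[4.1,4.9],\qquad J_+=[6+\tfrac1{16},\,6+\tfrac9{16}],$$
$$R_\pm=J_\pm\times[-3,3]\times[-1,1]^{n-2},\qquad R=R_-\cup R_+.$$
The map $T$ sends each $J_\pm$ affinely onto $[3.5,7.5]$, and $\varphi_x(c)=\frac32c\pm1$ on $R_\pm$. Thus $F_0$ expands each rectangle $J_\pm\times[-3,3]$ affinely onto a rectangle containing both in its interior, and it collapses $y$ to $0$.

Hence, for small $\mu>0$ and $g$ near $f$, the set $\Sigma_g=\bigcap_{k\in\mathbb Z}g^k(R)$ is a standard horseshoe. It is hyperbolic of index $2$ and conjugate to the full shift on two symbols.

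Call a curve **admissible** if it is the graph of a $C^1$ map $x\mapsto(c(x),y(x))$ on $[4,7]$ with
$$|c|\le\tfrac32,\qquad |y|_\infty\le1,\qquad |c'|\le\tfrac1{100},\qquad |y'|_\infty\le\tfrac1{100}.$$
The next lemma is the blender argument of [BD1].

**Lemma 6.** *If $g$ is sufficiently $C^1$-close to $F_0$ on $R$, then every admissible curve contains a point whose forward $g$-orbit stays in $R$.*

*Proof.* Let $\gamma$ be admissible. If $c(4)\ge0$, then $-0.03\le c\le1.5$ on $\gamma$, and we take the subarc over $J_-$. If $c(4)<0$, then $-1.5\le c\le0.03$, and we take the subarc over $J_+$.

In either case the subarc lies in $R$. Its $F_0$-image is a graph over $[3.5,7.5]$ with
$$|c|\le\tfrac54,\qquad y=0,\qquad |c'|\le\tfrac3{1000}.$$
These bounds improve the defining ones by margins independent of $\gamma$. So for $g$ close to $F_0$, the set $g(\gamma\cap R)$ contains an admissible curve, for every admissible $\gamma$.

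By induction, the nested compact sets $\gamma\cap\bigcap_{k=0}^Ng^{-k}(R)$ are all nonempty. Any point in their intersection works. ∎

**The orbit $P$ and the point $z$.** The point $(9.9,0,0)$ is fixed by $F_0$, with derivative $\operatorname{diag}(11,\frac12,0,\dots,0)$. For small $\mu>0$ it continues to a fixed point $P$ of $F_\mu$ of index $1$.

Since $F_\mu$ is affine on $\{9.1\le x\le9.95\}$, the segment of the unstable eigenline through $P$ in this slab lies in $W^u(P)$. As $\mu\to0$, the image of this segment converges to $[1.1,10.45]\times\{0\}\times\{0\}$.

So for small $\mu$ and $g$ near $f$, the manifold $W^u(P_g)$ contains an admissible curve. Lemma 6 gives $z_g\in W^u(P_g)$ with $\omega(z_g)\subset\Sigma_g$. Thus (B1) and (B2) hold with $\Lambda=P_g$.

**The orbit $Q$.** The points $(1.5,0,0)$ and $(\frac{56}9,-2,0)$ are fixed by $F_0$. Their derivatives are $\operatorname{diag}(3,\frac32,0,\dots,0)$ and $\operatorname{diag}(-8,\frac32,0,\dots,0)$. They continue to fixed points $Q\notin R$ and $S\in\Sigma_f$ of $F_\mu$, both of index $2$.

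Let $\Pi_0=[6.1,6.9]\times[-3,3]\times\{0\}$. All the maps $F_\mu$ are affine near $\Pi_0$, and
$$F_0(\Pi_0)=[0.8,7.2]\times[-3.5,5.5]\times\{0\}.$$
This rectangle contains both $\Pi_0$ and $(1.5,0,0)$ in its relative interior.

Let $\Pi_\mu$ be the part of the unstable eigenplane through $S$ that lies over $\Pi_0$. For small $\mu$ we have $F_\mu(\Pi_\mu)\supset\Pi_\mu$, and hence $F_\mu(\Pi_\mu)\subset W^u(S)$. This parallelogram converges to $F_0(\Pi_0)$ as $\mu\to0$.

The map $F_\mu$ is also affine on the ball of radius $\frac14$ about $(1.5,0,0)$. For small $\mu$, the manifold $W^s(Q)$ therefore contains the disc of radius $\frac18$ about $Q$ in its stable eigenspace. This disc converges to a disc through $(1.5,0,0)$ parallel to the $y$-space.

Hence $W^u(S)$ and $W^s(Q)$ meet transversally for small $\mu>0$. This proves (B3) for $f$, and so for all nearby $g$.

Fix $\mu>0$ small enough for all of the above, and then a small $C^1$-neighbourhood $\mathcal U$ of $f$. Every $g\in\mathcal U$ is Axiom A without cycles and has a bridge, whose set $K$ lies in $\operatorname{int}D$. Corollary 4 completes the proof of Theorem A. ∎

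## 4. Proof of Theorem B

Let $\dim M=n+1\ge4$. By the disc theorem, there is an isotopy $h_\theta$ of $\mathbb R^n$, $0\le\theta\le1$, with $h_0=\mathrm{id}$ and $h_1|_D=F_\mu|_D$. It can be taken supported in the interior of a closed ball $D'$ with $D\subset\operatorname{int}D'$, and stationary near $\theta=0,1$.

Let $Y_\theta$ be its generating field. The field $\partial_\theta+Y_\theta$ on $(\mathbb R/\mathbb Z)\times D'$ has return map $F_\mu$ on $\{0\}\times D$. Embed this solid torus in $M$ and extend the field smoothly to $M$.

Let $X$ be any $C^r$ field that is $C^1$-close to this one. Its component $X^\theta$ is close to $1$ on the solid torus. Its return map $f_X:D\to\operatorname{int}D$ is $C^1$-close to $F_\mu$. By §3.3, $f_X$ has a bridge with $K\subset\operatorname{int}D$. The proof of Proposition 3 uses the map only near $K$, so it applies to $f_X$.

**Realizing a local translation.** Let $\chi$ be a smooth function on $D'$, equal to $1$ near $z$ and supported in $N_{\rho/2}(z)$. Let $\beta$ be a smooth probability density supported in $(-\kappa,0)$. Put
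$$X_v(\theta,p)=X(\theta,p)+\beta(\theta)\chi(p)\,(0,v).$$
Then $X_v\to X$ in $C^r$ as $v\to0$.

Let $H_v$ be the holonomy of $X_v$ from $\{\theta=-\kappa\}$ to $\{\theta=0\}$, and put $\tau_v=H_v\circ H_0^{-1}$. Then $f_{X_v}=\tau_v\circ f_X$, and $\tau_v(p)$ is $C^1$ in $(v,p)$. For small $\kappa$, $\tau_v$ is the identity outside $U^0$. By the variational equation,
$$\partial_v\tau_v(z)\big|_{v=0}\longrightarrow X^\theta(0,z)^{-1}\,\mathrm{Id}\qquad(\kappa\to0).$$
So for a fixed small $\kappa$, the family $\tau_v$ is a local translation.

**Passing from the section to the flow.** Let $\hat K,\hat P,\hat Q$ be the unions of the $X$-trajectories through $K,P,Q$. They are compact subsets of the open solid torus, and they meet $\{\theta=0\}$ exactly in $K,P,Q$.

Take $\varepsilon$ from Proposition 3(b). By compactness and the bounds on $X^\theta$, there is $\varepsilon'>0$ with the following property for all small $v$. If a trajectory of $X_v$ lies in $N_{\varepsilon'}(\hat K)$ and meets both $N_{\varepsilon'}(\hat P)$ and $N_{\varepsilon'}(\hat Q)$, then its crossings of $\{\theta=0\}$ form a full orbit of $f_{X_v}$ satisfying (4). So for almost every small $v$, no such trajectory exists.

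On the other hand, let $\hat\Gamma_j$ be the closure of the $X_{v_j}$-trajectory through the points (5). It contains $\hat P\cup\hat Q$, and for large $j$ it lies in $N_{\varepsilon'/2}(\hat K)$. It is then at distance at least $\varepsilon'/2$ from every trajectory closure of $X_v$, for almost every small $v$. As in Corollary 4, $X$ is not tolerance stable.

Finally, join the backward $X$-trajectory of $a_j$ to the forward $X$-trajectory of $b_j$. This gives pseudotrajectories whose errors tend to $0$. If $X$ had orbital shadowing, Proposition 3(b) would give a trajectory in $W^u(\hat P)\cap W^s(\hat Q)$. These manifolds have dimensions $2$ and $n-1$ and share the flow direction. They cannot meet transversally in dimension $n+1$, so $X$ would not be Kupka–Smale. ∎

## 5. Proofs of Theorems C and D

A diffeomorphism has a **robust heterodimensional cycle** if it has transitive hyperbolic sets $\Lambda,\Sigma$ of different indices such that, for every $C^1$-nearby $g$,
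$$W^u(\Lambda_g)\cap W^s(\Sigma_g)\ne\emptyset\quad\text{and}\quad W^u(\Sigma_g)\cap W^s(\Lambda_g)\ne\emptyset.$$
The homoclinic class $H(P_0)$ of a hyperbolic periodic orbit $P_0$ is the closure of the union of the periodic orbits homoclinically related to it. We use three published results.

- **(G1)** For generic $g$ in $\mathrm{Diff}^1(M)$, the chain recurrence class of each hyperbolic periodic orbit equals its homoclinic class. The same holds generically in $\mathrm{Diff}^1_m(M)$, where this class is $M$ [BC].
- **(G2)** A generic $g\in\mathrm{Diff}^1(M)$ has a robust heterodimensional cycle in each of two cases: some chain recurrence class contains periodic orbits of different indices; or $g$ has finitely many classes and is not Axiom A without cycles [BD2].
- **(G3)** If $\dim M\ge3$, the diffeomorphisms that are Anosov or have a robust heterodimensional cycle are dense in $\mathrm{Diff}^1_m(M)$ ([C2, §0.3.a], [C3, §2.4]).

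**Lemma 7.** *Let $\mathcal D$ be $\mathrm{Diff}^1(M)$ or $\mathrm{Diff}^1_m(M)$. Let $\mathcal N$ be the interior in $\mathcal D$ of the set of diffeomorphisms with a bridge. Then every element of $\mathcal D$ with a robust heterodimensional cycle lies in $\overline{\mathcal N}$.*

*Proof.* Let $\mathcal V\subset\mathcal D$ be an open set on which the cycle persists, labelled so that $u(\Lambda)<u(\Sigma)$. Condition (B1) holds for some $z$ throughout $\mathcal V$, and (B2) and (B3) are open conditions. So it suffices to find $P$ and $Q$ for each $g\in\mathcal V$ satisfying (G1).

By the Anosov closing lemma, there is a hyperbolic periodic orbit $P_0$ of index $u(\Lambda)$ arbitrarily near $\Lambda_g$. Take it so near that its local unstable and stable manifolds meet, respectively, $W^s(x)$ and $W^u(x)$ transversally, for some $x\in\Lambda_g$.

Then $P_0$, $\Lambda_g$ and $\Sigma_g$ lie in one chain recurrence class, which is $H(P_0)$ by (G1). This class contains $\Sigma_g$, so it meets the open set $M\setminus\Lambda_g$. Hence some periodic orbit $P$ homoclinically related to $P_0$ is disjoint from $\Lambda_g$. By the inclination lemma, $W^u(P)$ meets $W^s(x)$ transversally. This is (B2).

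The same argument for $g^{-1}$ and $\Sigma_g$ gives (B3). ∎

*Proof of Theorem C.* Part 1 follows from Lemma 7 and Corollary 4.

The set $\overline{\mathcal N}\setminus\mathcal N$ is nowhere dense, and no element of $\mathcal N$ is tolerance stable. So a generic tolerance stable diffeomorphism lies outside $\overline{\mathcal N}$. By Lemma 7 it has no robust cycle. Now (G2) gives part 2.

A transitive diffeomorphism has the single chain recurrence class $M$. By (G2) and Lemma 7, the robustly transitive diffeomorphisms that are Anosov or lie in $\mathcal N$ form an open and dense subset of the robustly transitive ones. Anosov diffeomorphisms are tolerance stable, since nearby maps are conjugate to them by homeomorphisms close to the identity. This proves part 3. ∎

*Proof of Theorem D.* Take $\mathcal D=\mathrm{Diff}^1_m(M)$, and let $\mathcal G$ be the union of $\mathcal N$ and the set of Anosov elements. It is open, and it is dense by (G3) and Lemma 7. Its Anosov elements are tolerance stable. The others have bridges, so by Corollary 4 they are not. ∎

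## 6. Proof of Theorem E

Let $\dim M=2$, and let $\mathcal H\subset\mathrm{Diff}^r(M)$ be the open set of Axiom A diffeomorphisms without cycles. For an open set $\mathcal O\subset\mathcal K(M)$, put
$$\mathcal E(\mathcal O)=\{g\in\mathcal H:\Gamma_g(x)\in\mathcal O\text{ for some }x\}.$$

**Claim.** *The interior of $\mathcal E(\mathcal O)$ is dense in $\mathcal E(\mathcal O)$.*

Let $\Gamma_g(x)\in\mathcal O$. If $x\in\Omega(g)$, then $g$ is an interior point by (H1).

Otherwise $x\in W^u(a)\cap W^s(b)$ for some $a,b\in\Omega(g)$. Both manifolds have positive dimension, so they are transverse at $x$ unless they are two tangent curves.

In the tangent case, take a closed disc about $x$ that misses $\Omega(g)$ and the rest of the orbit of $x$. Replace $g$ by $\tau\circ g$, where $\tau$ is supported in this disc, is $C^r$-close to the identity, and is a small nontrivial rotation about $x$ near $x$. The orbits of $x,a,b$ and the germ of $W^s(b)$ at $x$ do not change. The germ of $W^u(a)$ at $x$ is rotated. So we may assume that the intersection is transverse.

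By (H1), each nearby $h$ has a point $x_h\in W^u(a_h)\cap W^s(b_h)$ close to $x$, lying in the continuations of fixed compact pieces of these manifolds. Uniform contraction along stable and unstable manifolds gives
$$\sup_{k\in\mathbb Z}d(h^k(x_h),g^k(x))\to0\qquad(h\to g).$$
Hence $\Gamma_h(x_h)\in\mathcal O$ for all $h$ near $g$. This proves the claim.

Now let $\mathcal O$ range over a countable base of $\mathcal K(M)$, and remove from $\mathcal H$ the boundaries of the open sets $\operatorname{int}\mathcal E(\mathcal O)$. What remains is residual. For $f$ in this residual set, the claim gives
$$f\in\overline{\mathcal E(\mathcal O)}\ \Longrightarrow\ f\in\operatorname{int}\mathcal E(\mathcal O).$$

Let $g_j\to f$. If a basic open set meets $\mathbf{Orb}(f)$, it therefore meets $\mathbf{Orb}(g_j)$ for all large $j$. If it meets $\mathbf{Orb}(g_j)$ for infinitely many $j$, it meets $\mathbf{Orb}(f)$. Since $\mathcal K(M)$ is compact, these two statements imply $\mathbf{Orb}(g_j)\to\mathbf{Orb}(f)$. ∎

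## References

[AD] F. Abdenur and L. J. Díaz, Pseudo-orbit shadowing in the $C^1$ topology, *Discrete Contin. Dyn. Syst.* 17 (2007), 223–245.

[BC] C. Bonatti and S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004), 33–104.

[BD1] C. Bonatti and L. J. Díaz, Persistent nonhyperbolic transitive diffeomorphisms, *Ann. of Math.* 143 (1996), 357–396.

[BD2] C. Bonatti and L. J. Díaz, Robust heterodimensional cycles and $C^1$-generic dynamics, *J. Inst. Math. Jussieu* 7 (2008), 469–525.

[BDT] C. Bonatti, L. J. Díaz and G. Turcat, Pas de "shadowing lemma" pour des dynamiques partiellement hyperboliques, *C. R. Acad. Sci. Paris Sér. I* 330 (2000), 587–592.

[C1] S. Crovisier, Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms, *Publ. Math. IHÉS* 104 (2006), 87–141.

[C2] S. Crovisier, *Perturbation de la dynamique de difféomorphismes en topologie $C^1$*, Astérisque 354 (2013). Section numbers refer to arXiv:0912.2896.

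[C3] S. Crovisier, Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification, *Proc. ICM 2014*; arXiv:1405.0305.

[H] M. W. Hirsch, *Differential Topology*, Springer, 1976.

[K] S. Kryzhevich, Sets of invariant measures and Cesaro stability, arXiv:1704.06138.

[KH] A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[M] M. Mazur, Tolerance stability conjecture revisited, *Topology Appl.* 131 (2003), 33–38.

[O] K. Odani, Generic homeomorphisms have the pseudo-orbit tracing property, *Proc. Amer. Math. Soc.* 110 (1990), 281–284.

[PRS] S. Yu. Pilyugin, A. A. Rodionova and K. Sakai, Orbital and weak shadowing properties, *Discrete Contin. Dyn. Syst.* 9 (2003), 287–308.

[PT] S. Yu. Pilyugin and S. B. Tikhomirov, Sets of vector fields with various shadowing properties, arXiv, October 2010.

[S] S. Smale, Structurally stable systems are not dense, *Amer. J. Math.* 88 (1966), 491–496.

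[Sh] M. Shub, *Global Stability of Dynamical Systems*, Springer, 1987.

[T1] F. Takens, On Zeeman's tolerance stability conjecture, in *Manifolds – Amsterdam 1970*, Lecture Notes in Math. 197, Springer, 1971, 209–219.

[T2] F. Takens, Tolerance stability, in *Dynamical Systems – Warwick 1974*, Lecture Notes in Math. 468, Springer, 1975, 293–304.

[W] W. White, On the tolerance stability conjecture, in *Dynamical Systems (Salvador, 1971)*, Academic Press, 1973, 663–665.
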